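\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Automorphism groups of finitely generated subgroups\\ of right-angled Artin groups}
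\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the automorphism group of every finitely generated subgroup of a right-angled Artin group has finite virtual cohomological dimension and satisfies the Tits alternative. More generally, for every finitely generated group $G$ and every right-angled Artin group $A$, the same holds for the group of permutations induced by $\Out(G)$ on the conjugacy classes of homomorphisms $G\to A$. This contains theorems of Charney--Vogtmann and Horbez on right-angled Artin groups, and of Fioravanti on compact special groups.
\end{abstract}

\section{Introduction}

A finite simplicial graph $\G$ defines a right-angled Artin group $A=A_\G$, with one generator for each vertex and one commutation relation for each edge. Much of the importance of these groups comes from their subgroups. Among the finitely generated ones are the compact special groups of Haglund and Wise \cite{HW}, but also Bestvina--Brady groups, fibre products of free groups, and kernels of Rips constructions. Such a subgroup may be distorted, may fail to be finitely presented, and may have infinitely generated centralizers. The automorphism groups of free groups and of free abelian groups have finite virtual cohomological dimension (vcd) and satisfy the Tits alternative. We ask whether these properties persist for all finitely generated subgroups of $A$.

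Charney and Vogtmann proved that $\Out(A)$ is virtually torsion-free and has finite vcd, by restricting automorphisms to maximal join subgroups \cite{CV09}. They raised the question of the Tits alternative and settled it for many graphs \cite{CV11}, and Horbez settled it in general \cite{Hor}. Fioravanti extended both results to virtually compact special groups \cite{F2}. These arguments are inductions over the product subgroups of the group, which in each case belong to the same class and fall into finitely many conjugacy classes. Neither fact holds for a general finitely generated subgroup of $A$. Results are available for particular families, such as Bestvina--Brady groups \cite{Lei}. On the other hand, a Rips construction gives a finitely generated $G\leq A$ for which $\Out(G)$ contains Thompson's group $V$, so no such theorem holds for all outer automorphism groups.

In this paper we show that conjugation in $A$ is the only source of this failure. For an arbitrary finitely generated group $G$, let $\Out_A(G)$ be the group of permutations induced by $\Out(G)$ on $\Hom(G,A)/A$, the set of conjugacy classes of homomorphisms. Thus $\Out_A(A)=\Out(A)$. We prove that $\Out_A(G)$ is virtually torsion-free and has finite vcd, and that each of its subgroups is virtually polycyclic or contains $F_2$ (Theorem~\ref{main}). It follows that the full group $\Aut(G)$ has these properties whenever $G$ is finitely generated and embeds in $A$, or is merely residually $A$ (Corollary~\ref{aut}). This includes all limit groups over right-angled Artin groups.

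Our induction is on the target rather than on $G$: we use the retractions of $A$ in place of restrictions to subgroups. To handle the kernel we construct an orthogonal representation of $A$ whose traces determine lengths. This makes $\Hom(G,A)$ into a Noetherian space and replaces finiteness arguments about subgroups by dimension counts. We then follow the approach of Paulin and Rips--Sela \cite{Pau,RS}, using the work of Guirardel and Levitt on splittings.

\section{Parabolic subgroups}\label{parabolic}

Let $\G$ have $n$ vertices. For a full subgraph $\Lambda$, let $r_\Lambda\colon A\to A_\Lambda$ be the retraction killing the other generators, and write $r_v=r_{\G-v}$. Conjugates of the groups $A_\Lambda$ are \emph{parabolic}. An element is \emph{full} if it lies in no proper parabolic subgroup. We call $\G$ \emph{irreducible} if $n\geq2$ and $\G$ is not a join. We use the following standard facts.
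\begin{enumerate}
\item Intersections of parabolic subgroups are parabolic, and a strictly increasing chain of proper parabolic subgroups has at most $n$ terms. The normalizer of a parabolic subgroup $P$ is a parabolic subgroup of the form $P\times P^\perp$ \cite{AM}. If $\G$ is irreducible and $1\neq P\neq A$, this normalizer is proper.
\item The centralizer $C(a)$ of an element $a\neq1$ is the product of a free abelian group containing $a$ and a parabolic subgroup \cite{Ser}. If $\G$ is irreducible, $C(a)$ is infinite cyclic when $a$ is full, and lies in a proper parabolic subgroup otherwise.
\item $A$ is residually torsion-free nilpotent \cite{DK}, so roots are unique and no non-trivial element is conjugate to its inverse. Solvable subgroups of $A$ are abelian \cite{Bau}.
\end{enumerate}

For a vertex $v$, let $T_v$ be the Bass--Serre tree of $A$ as an HNN extension of $A_{\G-v}$ over $A_{lk(v)}$, and let $\ell_v$ be its translation length function. The sum $\ell(a)=\sum_v\ell_v(a)$ is the least word length of a conjugate of $a$. An element is full if and only if it is hyperbolic in every $T_v$. The next lemma is a form of Fioravanti's analysis of arc stabilizers in \cite{F1}. Put $\kappa=5(n+1)$.

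\begin{lemma}\label{segment}
Suppose a finite set $X\subset A$ moves both endpoints of a segment $I\subset T_v$ by at most $\lambda$, where $|I|>2\kappa\lambda>0$. Let $I'$ be obtained by removing length $\kappa\lambda$ from each end of $I$. Then $X$ lies in a subgroup $M$ such that every $a\in M$ moves every point of $I'$ by exactly $\ell_v(a)$. Moreover $M$ is a proper parabolic subgroup or the centralizer of a non-trivial element.
\end{lemma}

\begin{proof}
Let $I_j$ be obtained by removing length $5j\lambda$ from each end of $I$, and let $P_j$ be its pointwise stabilizer, a proper parabolic subgroup. The segment $I_1$ lies in the axis or fixed set of each $x\in X$. If all elements of $X$ are elliptic, take $M=P_1$.

Otherwise let $x_0\in X$ be hyperbolic, and choose $1\leq j\leq n$ with $P_j=P_{j+1}=:P$. Each $x^{\pm1}$ maps $I_{j+1}$ into $I_j$, so $X$ normalizes $P$. The $P^\perp$-coordinate $x'$ of $x$ agrees with $x$ on $I_j$. Hence a commutator $[x',y']$ fixes $I_{j+1}$, and lies in $P\cap P^\perp=1$. Thus $z=x_0'$ commutes with $X$. The $P$-coordinate of $x_0$ commutes with $x_0$ and fixes a point of its axis, so it fixes the whole axis. Therefore $z$ is hyperbolic with the same axis as $x_0$. The group $M=C(z)$ acts on this axis by translations.
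\end{proof}

\begin{corollary}\label{axes}
Let $\G$ be irreducible and let $z$ be full, with axis $L\subset T_v$. If $aL\cap L$ is longer than $2\kappa\ell_v(z)$, then $a\in C(z)$.
\end{corollary}

\begin{proof}
Apply the lemma to $X=\{z,aza^{-1}\}$. Since $M$ contains a full element, it is cyclic. Comparing lengths gives $aza^{-1}=z^{\pm1}$, and the sign must be positive.
\end{proof}

\section{An orthogonal representation}

Let $k=\R((\eps))$, an ordered field, and let $U_N$ be the group of orthogonal $N\times N$ matrices over $\R[[\eps]]$ which are congruent to the identity modulo $\eps$. Agol observed that right-angled Artin groups embed in compact orthogonal groups \cite{Agol}. We need an embedding with some additional properties.

\begin{proposition}\label{rep}
There is a faithful representation $\sigma\colon A\to U_N$ such that:
\begin{enumerate}
\item $\tr\sigma(a)$ determines $\ell_v(a)$ for every $v$;
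\item the condition $\ell_v(a)=0$ is a polynomial equation in the entries of $\sigma(a)$;
\item if $M$ is parabolic or a centralizer and $\sigma(a)$ lies in the $k$-span of $\sigma(M)$, then $a\in M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $\pi\colon A_{\G-v}\to U_m$ is faithful. Give $M_m(k)\oplus ke$ the inner product which is $\tr(XY^T)$ on the first summand and makes $e$ a unit vector orthogonal to it. Let $g\in A_{\G-v}$ fix $e$ and act on matrices by
\[
X\mapsto \pi(g)\,X\,\pi(r_{lk(v)}g)^{-1}.
\]
This action is faithful, and the stabilizer of the unit vector $w=\mathrm{Id}/\sqrt m$ is $A_{lk(v)}$. Let $v$ rotate the plane of $w$ and $e$ through an angle $\theta_v\in\eps\R[[\eps]]$ and fix its orthogonal complement. This defines $\sigma_v\colon A\to U_{m^2+1}$. Choose $\theta_v$ so that $\mu_v=\exp(i\theta_v)$ is transcendental over the countable field generated by $i$, $\sqrt m$ and the entries of $\pi$. Then $\tr\sigma_v(a)$ is a Laurent polynomial in $\mu_v$ over that field. We claim that its degree is $\ell_v(a)$.

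This is clear if $a$ is elliptic, or is conjugate to $v^jc$ with $c\in A_{lk(v)}$. Otherwise $a$ is conjugate to $v^{j_1}g_1\cdots v^{j_s}g_s$, with $j_t\neq0$ and $g_t\in A_{\G-v}\setminus A_{lk(v)}$, and $\ell_v(a)=\sum|j_t|$. The eigenvectors of $v$ for $\mu_v^{\pm1}$ are $w\mp ie$. Expanding each $v^{j_t}$ in terms of its eigenprojections, we find that no exponent exceeds $\sum|j_t|$, and that the coefficient of this power of $\mu_v$ is
\[
\prod_t\tfrac12\bigl(\langle w,g_tw\rangle\pm1\bigr).
\]
It is non-zero because $g_tw\neq\pm w$. This proves the claim, and shows that $\sigma_v$ is faithful.

By induction on $n$ there is therefore a faithful $\pi\colon A\to U_m$. Construct each $\sigma_v$ from the restriction of this $\pi$, choosing the $\mu_v$ algebraically independent, and put
\[
\sigma=\bigoplus_v\sigma_v\ \oplus\ \bigoplus_\Lambda\pi r_\Lambda .
\]
The degree of $\tr\sigma(a)$ in $\mu_v$ is $\ell_v(a)$, which gives (i). The equation for (ii) is $\tr\sigma_v(a)=\tr\pi(r_va)\,\tr\pi(r_{lk(v)}a)$. For (iii), the subgroup $A_\Lambda$ is defined by the linear condition that the blocks $\pi$ and $\pi r_\Lambda$ agree, and centralizers are also defined by linear conditions.
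\end{proof}

Let $G$ be a finitely generated group. A \emph{regular function} on $\Hom(G,A)$ is a polynomial over $k$ in the entries of the matrices $\sigma\rho(g)$, $g\in G$. These functions form a finitely generated algebra, so their zero sets define a Noetherian topology, and $\Hom(G,A)$ has finitely many irreducible components. Let $\IA(G)$ be the group of automorphisms acting trivially on $H_1(G;\Q)$.

\begin{lemma}\label{poly}
Let $\phi\in\IA(G)$, let $\rho\in\Hom(G,A)$ and let $f$ be a regular function. If $f(\rho\phi^j)=0$ for infinitely many integers $j$, then this holds for all $j$. In particular, $\phi$ preserves each irreducible component.
\end{lemma}

\begin{proof}
We may assume that $f$ has coefficients in $\R[[\eps]]$. Let $I$ be the augmentation ideal of $\Q G$. Each $I^c/I^{c+1}$ is a quotient of a tensor power of $H_1(G;\Q)$, so $\phi$ acts unipotently on $\Q G/I^c$. The reduction of $\sigma\rho$ modulo $\eps^c$ factors through this algebra. Hence each coefficient of the power series $f(\rho\phi^j)$ is a polynomial in $j$. The last statement follows because some power of $\phi$ preserves each component.
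\end{proof}

We next show that traces detect the action of $\IA(G)$ on conjugacy classes. The following lemma is a variant of results of Antol\'in, Minasyan and Sisto \cite{AMS}.

\begin{lemma}\label{pointwise}
Let $H\leq A$ be finitely generated, and let $\alpha\colon H\to A$ be a homomorphism sending each element to a conjugate. Then $\alpha$ is conjugation by an element of $A$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. If $\G$ is a join, treat the factors separately. If $H$ is elliptic in some $T_v$, so is $\alpha(H)$, and we conjugate both into the retract $A_{\G-v}$. So assume that $\G$ is irreducible and that $H$ contains a hyperbolic element $h_v$ for each $T_v$. The entries of $\sigma(\prod h_v^{j_v})$ are power series whose coefficients are polynomials in the exponents. By Proposition~\ref{rep}(ii), some such product $z$ is full.

Let $L$ be the axis of $z$ in one tree $T_v$, and let $C=C(z)$. We may assume $\alpha(z)=z$. If $H\leq C$ we are done, since roots are unique. Otherwise $H$ acts irreducibly, by Corollary~\ref{axes}. As $\alpha$ preserves $\ell_v$, there is an $\alpha$-equivariant isometry $f$ between the minimal subtrees of $H$ and $\alpha(H)$ \cite{CM}. It acts on $L$ as a translation.

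Let $h\in H\setminus C$. For large $m$, the axis of $hz^m$ consists of segments of length $m\ell_v(z)-O(1)$ in the lines $(hz^m)^jL$, separated by segments of bounded length. The same holds for $\alpha(h)z^m$. By Corollary~\ref{axes}, an element $a$ conjugating $hz^m$ to $\alpha(h)z^m$ sends $L$ to one of the lines $(\alpha(h)z^m)^jL$. Adjusting $a$, we may assume $aL=L$. Then $a\in C$ and $ahL=\alpha(h)L=f(hL)$. Comparing projections to $L$, we see that $a$ and $f$ agree on $L$, so $a$ does not depend on $h$. After conjugating $\alpha$ by $a^{-1}$, we have $\alpha(h)\in hC$ for all $h\in H\setminus C$. Applying this to $h^{-1}$ gives $\alpha(h)\in hC\cap Ch=\{h\}$. These elements $h$ generate $H$.
\end{proof}

\begin{proposition}\label{detect}
An element $\phi\in\IA(G)$ acts trivially on $\Hom(G,A)/A$ if and only if $\tr\sigma\rho\phi=\tr\sigma\rho$ for all $\rho\in\Hom(G,A)$.
\end{proposition}

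\begin{proof}
One direction is clear. For the other, fix $\rho$ and $g\in G$. The elements $\rho\phi^j(g)$ all have the same length $\ell$, so they lie in finitely many conjugacy classes. Let $p$ be a prime for which $H_1(G;\Z)$ has no $p$-torsion. By a theorem of Toinet \cite{Toi}, $A$ is conjugacy $p$-separable, so these classes remain distinct in some finite $p$-quotient $P$ of $A$. Since $\phi$ is trivial on $H_1(G;\Z/p)$, it acts on $\Hom(G,P)$ with order a power of $p$. Thus the conjugacy class of $\rho\phi^j(g)$ is periodic in $j$, with period a power of $p$. Using a second prime, we see that it is constant. Hence $\rho$ and $\rho\phi$ have the same kernel, and Lemma~\ref{pointwise} applies to $\rho(g)\mapsto\rho\phi(g)$.
\end{proof}

\section{Singular subgroups}\label{singular}

From here to the end of Section~\ref{flexible}, $\G$ is irreducible, $G$ is finitely generated, and $Z$ is an irreducible component of $\Hom(G,A)$ with $\bigcap_{\rho\in Z}\ker\rho=1$. Then $G$ inherits the properties listed in (iii) at the start of Section~\ref{parabolic}. We study the group
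\[
E=\{\phi\in\IA(G)\ :\ r_v\rho\phi\text{ is conjugate to }r_v\rho\text{ for all }\rho\in Z\text{ and all }v\},
\]
which contains $\Inn(G)$.

Let $K$ be the fraction field of the ring of regular functions on $Z$. A sum of squares of $k$-valued functions vanishes only if each of them does, so $K$ can be ordered. Regarding the entries of $\sigma\rho(g)$ as functions of $\rho$, we obtain a faithful representation and its character,
\[
\tau\colon G\to O(N,K),\qquad \chi=\tr\tau .
\]
For $S\subset G$, let $\spn(S)$ be the $K$-span of $\tau(S)$. The \emph{depth} of a subgroup $H$ is $\dim\spn(H)\leq N^2$. Only the trivial subgroup has depth $1$. If $H\leq B\leq G$, the \emph{closure} of $H$ in $B$ is the subgroup $\{b\in B:\tau(b)\in\spn(H)\}$. An element of $\IA(G)$ changes $\tau$ by an automorphism of $K$, so it preserves depths and closures.

An ultrafilter $\omega$ on $Z$ is \emph{generic} if it contains all non-empty open sets. A polynomial equation which holds for $\omega$-almost every $\rho$ then holds on all of $Z$. Also, if $X$ is finite and $\tau(g)\in\spn(X)$, then $\sigma\rho(g)$ lies in the $k$-span of $\sigma\rho(X)$ for almost every $\rho$.

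\begin{definition}
A subgroup $S\leq G$ is \emph{singular} if there is a vertex $v$ such that $\ell_v(\rho(s))=0$ for all $s\in S$ and $\rho\in Z$. An element is \emph{regular} if it lies in no singular subgroup.
\end{definition}

Both notions are invariant under $\IA(G)$. By Proposition~\ref{rep}(ii), if $g$ is regular then $\rho(g)$ is full for all $\rho$ in a non-empty open set.

\begin{lemma}\label{sing}
\begin{enumerate}
\item The closure and the normalizer of a non-trivial singular subgroup are singular.
\item The centralizer of a regular element is abelian and equal to its normalizer, and its non-trivial elements are regular.
\item If $S$ is singular and $\phi\in E$, then $\chi\phi=\chi$ on $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $S\neq1$ be singular, let $X\subset S$ be finite with $\spn(X)=\spn(S)$, and fix a generic $\omega$. For almost every $\rho$, the smallest parabolic subgroup $P_\rho$ containing $\rho(X)$ is non-trivial and proper. So there is a vertex $v$ such that $\Norm(P_\rho)$ is almost always elliptic in $T_v$. If $g$ lies in the closure or the normalizer of $S$, then $\tau(g)$ normalizes $\spn(S)$. By Proposition~\ref{rep}(iii), $\rho(g)$ almost always normalizes $P_\rho$. Hence $\ell_v(\rho(g))=0$ almost everywhere, and so on all of $Z$.

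(ii) If $g$ is regular, then $C(\rho(g))$ is cyclic and self-normalizing on a non-empty open set, by Corollary~\ref{axes}. This gives the first two assertions, and the third follows from (i).

(iii) An element which is elliptic in $T_v$ is conjugate to its image under $r_v$. So the elements $\rho\phi(s)$, $r_v\rho\phi(s)$, $r_v\rho(s)$ and $\rho(s)$ are all conjugate.
\end{proof}

Let $B\leq G$, and let $D\leq E$ contain conjugation by each element of $B$. Write $D_B$ for the stabilizer of $B$ in $D$, and define
\[
O_D(B)=D_B\big/\{\phi\in D_B:\chi\phi=\chi\text{ on }B\}.
\]
This is the group of permutations induced by $D_B$ on the functions $\tr\sigma\rho|_B$, $\rho\in Z$. By Lemma~\ref{poly} it is torsion-free, and by Lemma~\ref{sing} it is trivial if $B$ is singular. Our aim is to understand $O_E(G)$. If $G$ has non-trivial centre, then it is singular or abelian, and $O_E(G)=1$. We therefore assume that $G$ has trivial centre.

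\section{The kernel of the restriction homomorphism}

Call a group \emph{tame} if it is virtually torsion-free, has finite vcd, and each of its subgroups is virtually polycyclic or contains $F_2$. Tameness passes to subgroups, finite direct products and finite-index overgroups. A virtually torsion-free extension of one tame group by another is tame, by Serre's theorem and the subadditivity of cohomological dimension. The groups $GL_m(\Z)$ are tame. So are $\Out(F_m)$ \cite{CuV,BFH} and the mapping class groups of compact surfaces \cite{Har,Iva}; for non-orientable surfaces one passes to the orientation cover.

\begin{lemma}\label{linear}
Let $L$ be a group of semisimple matrices with entries in a finitely generated subring of $K$, and let $L'$ be a normal subgroup which is Zariski closed in $L$. Then $L/L'$ is tame.
\end{lemma}

\begin{proof}
The quotient of the Zariski closure of $L$ by that of $L'$ is a linear algebraic group, and the quotient map preserves semisimplicity. So $L/L'$ is a group of semisimple matrices over a finitely generated domain of characteristic zero. It is virtually torsion-free by Selberg's lemma. Alperin and Shalen \cite{AS} proved that a group of matrices over such a domain has finite vcd if its unipotent subgroups have bounded Hirsch length, and here they are trivial. A subgroup not containing $F_2$ is virtually solvable \cite{Tits}. As it has no unipotent elements, it is virtually diagonalizable. The unit group of a finitely generated domain is finitely generated, so this subgroup is virtually polycyclic.
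\end{proof}

In particular $G$ is tame, and its abelian subgroups are finitely generated.

\begin{lemma}\label{orth}
Suppose a group $\Delta$ acts on the underlying set of a subgroup $B\leq G$ and preserves the function $\chi(bb'^{-1})$ of pairs. Then the action extends to a linear action on $\spn(B)$ by semisimple matrices with entries in a finitely generated subring of $K$.
\end{lemma}

\begin{proof}
We have $\chi(bb'^{-1})=\tr(\tau(b)\tau(b')^T)$, and this inner product is positive definite. So $\Delta$ preserves the linear relations among the $\tau(b)$, and acts orthogonally on $\spn(B)$. Choose a basis contained in $\tau(B)$. The coordinates of each $\tau(b)$ lie in the ring generated by the entries of $\tau(G)$ and the inverse of the Gram determinant.
\end{proof}

All actions on simplicial trees are without inversions. A $B$-tree $T$ is \emph{$D_B$-invariant} if for each $\phi\in D_B$ there is an automorphism $f$ of $T$ with $f(bx)=\phi(b)f(x)$. The next theorem plays the part of the restriction homomorphism of \cite{CV09}. The kernel there is free abelian, and here it is linear. Nothing is assumed about the edge groups.

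\begin{theorem}\label{restrict}
Let $T$ be a $D_B$-invariant $B$-tree with finite quotient. If $O_D(B_w)$ is tame for every vertex stabilizer $B_w$, then $O_D(B)$ is tame.
\end{theorem}

\begin{proof}
Let $\widetilde D$ be the group of pairs $(\phi,f)$ as above for which $f$ acts trivially on $T/B$. It contains $B$ as a normal subgroup, and its image $O^0$ in $O_D(B)$ has finite index. For each vertex $w$ we have $\widetilde D/B\cong\mathrm{Stab}_{\widetilde D}(w)/B_w$, and this group maps to $O_D(B_w)$. Taking one $w$ from each orbit, we obtain a restriction homomorphism
\[
O^0\to\prod_w O_D(B_w).
\]
Its kernel $O^1$ is the image of the group $\widetilde D^1$ of pairs with $\chi\phi=\chi$ on every $B_w$. Since $O_D(B)$ is torsion-free, it suffices to show that $O^1$ is tame.

For each oriented edge $e$ of $T/B$, choose a lift starting at the chosen lift of its origin. Let $\bar e$ be the opposite edge. Choose $t_e\in B$ taking the lift of $\bar e$ to the reverse of the lift of $e$, with $t_{\bar e}=t_e^{-1}$. Let $\Delta$ be the group, under coordinatewise multiplication, of families $(f_e)$ of elements of $\widetilde D^1$ such that all $f_e$ lie in one coset of $B$, each $f_e$ fixes the lift of $e$, and $f_et_e=t_ef_{\bar e}$. Then $\Delta$ maps onto $\widetilde D^1/B$, and hence onto $O^1$.

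If $e$ and $e'$ have the same origin $w$, then $\Delta$ acts on the set $B_w$ by $b\mapsto f_ebf_{e'}^{-1}$. This action preserves $\chi(bb'^{-1})$, because $f_e\in\widetilde D^1$. Let $L$ be the image of $\Delta$ in the direct sum, over all such pairs $(e,e')$, of the representations given by Lemma~\ref{orth}.

Every element of $B$ is elliptic or conjugate to a product $b=t_{e_1}b_1\cdots t_{e_m}b_m$, where $e_1,\dots,e_m$ is a closed path in $T/B$ and $b_j$ lies in the vertex group at the end of $e_j$. We have
\[
f_{e_1}bf_{e_1}^{-1}=t_{e_1}(f_{\bar e_1}b_1f_{e_2}^{-1})\,t_{e_2}(f_{\bar e_2}b_2f_{e_3}^{-1})\cdots t_{e_m}(f_{\bar e_m}b_mf_{e_1}^{-1}).
\]
So an element of $\Delta$ is trivial in $O^1$ if and only if its image in $L$ preserves the multilinear form $\tr(\tau(t_{e_1})X_1\cdots\tau(t_{e_m})X_m)$ of every closed path. This is a Zariski closed condition, and Lemma~\ref{linear} applies.
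\end{proof}

\section{Rigid subgroups}

A \emph{splitting} of $B$ is a minimal action on a simplicial tree with no global fixed point. It is \emph{relative to} a family $\cH$ if every member of $\cH$ fixes a vertex. Our families are closed under conjugation and under taking subgroups. Suppose $B$ is \emph{finitely generated relative to} $\cH$, that is, generated by a finite set and finitely many members of $\cH$. Then a splitting relative to $\cH$ has finite quotient. If its edge groups belong to $\cH$, each vertex group $B_w$ is finitely generated relative to the family $\cH_w$ of members of $\cH$ which it contains \cite[Section 1]{Gui}. In that case any splitting of $B_w$ relative to $\cH_w$ can be used to refine the splitting of $B$.

A \emph{$d$-splitting} of $B\leq G$ is a splitting whose edge groups are singular, closed in $B$, and of depth $d$. Thus a $1$-splitting is a free splitting. A vertex is \emph{big} if its stabilizer has depth greater than $d$. The stabilizer of any other vertex equals each incident edge group. The \emph{complexity} of a $d$-splitting $T$ is $2b_1(T/B)$ plus the number of big vertices of $T/B$. We bound it by a dimension count in the spirit of Linnell \cite{Lin}.

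\begin{lemma}\label{maximal}
Let $B$ be finitely generated relative to $\cH$, and consider only splittings relative to $\cH$. Assume either that $d=1$, or that $\cH$ contains all singular subgroups of $B$ and $B$ has no $d'$-splitting with $d'<d$. Then $d$-splittings have bounded complexity. If $T$ is one of maximal complexity, then its vertex groups $B_w$ have no $d'$-splitting relative to $\cH_w$ with $d'\leq d$, and they are elliptic in every $d$-splitting of $B$.
\end{lemma}

\begin{proof}
Let $B$ act on $M=M_N(K)$ by conjugation through $\tau$, and put $h(S)=\dim H^0(S;M)$ for $S\leq B$. The algebra $\spn(S)$ is closed under transposition, so it is semisimple and equals its double commutant. Hence $h(B_w)<h(B_e)$ whenever $e$ is an edge at a big vertex $w$. In the exact sequence
\[
\bigoplus_wH^0(B_w;M)\to\bigoplus_eH^0(B_e;M)\to H^1(B;M)\to\bigoplus_wH^1(B_w;M),
\]
the image of the second map consists of classes vanishing on all members of $\cH$. These form a space of finite dimension $c$, by relative finite generation. So $\sum h(B_e)-\sum h(B_w)\leq c$. Choose a rooted spanning tree of $T/B$, and pair each vertex other than the root with the edge leading towards the root. We find that $b_1(T/B)$ plus the number of big vertices is at most $c+N^2+1$.

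Let $T$ have maximal complexity, and suppose $B_w$ has a one-edge $d'$-splitting over $H$, with $d'\leq d$. The closure $\overline H$ of $H$ in $B$ is singular, and trivial if $d=1$, so it fixes a vertex of $T$. We have $H=B_w\cap\overline H$. If $\overline H$ does not fix $w$, then $H=B_e\cap\overline H$, where $e$ is the edge at $w$ leading towards the fixed set of $\overline H$. In either case $H$ is closed in $B$. Refine $T$ at $w$. Collapsing the old edges gives a $d'$-splitting of $B$, so $d'=d$ and the refinement is a $d$-splitting. It either replaces $w$ by two big vertices, or increases $b_1$ and loses at most one big vertex. Both contradict maximality.

Finally, if $B_w$ were not elliptic in another $d$-splitting, collapsing all but one orbit of edges in its minimal subtree would give a $d'$-splitting of $B_w$ with $d'\leq d$.
\end{proof}

Let $\cA$ consist of the cyclic subgroups of $G$, including the trivial one, and the abelian subgroups containing a regular element. By Lemma~\ref{sing}, $\cA$ is closed under taking subgroups.

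\begin{definition}
A \emph{rigid triple} $(B,D,\cP)$ consists of a subgroup $B\leq G$, a subgroup $D\leq E$ which preserves $B$ and contains conjugation by $B$, and a $D$-invariant family $\cP$ of subgroups of $B$ containing the singular ones, such that:
\begin{enumerate}
\item $\chi\phi=\chi$ on each member of $\cP$, for all $\phi\in D$;
\item $B$ is finitely generated relative to $\cP$;
\item $B$ does not split over a member of $\cA$ relative to $\cP$.
\end{enumerate}
\end{definition}

We need the following case of the relative version of the main theorem of \cite{Gui}. Stabilizers of arcs and tripods are pointwise stabilizers.

\begin{theorem}[Guirardel]\label{guirardel}
Let $B$ be generated by a finite set and subgroups $S_1,\dots,S_r$. Suppose $B$ acts minimally and non-trivially on an $\R$-tree $Y$, and each $S_i$ fixes a point. Assume that tripod stabilizers are trivial, and that an arc with non-trivial stabilizer has the same stabilizer as all its subarcs. Then either $B$ splits freely relative to the $S_i$, or $Y$ is a graph of actions whose vertex actions are simplicial, axial or of Seifert type.
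\end{theorem}

Here an axial action is an action on a line with dense orbits and finitely generated image. An action of Seifert type is, modulo its kernel, dual to an arational measured foliation on a compact $2$-orbifold.

\begin{proposition}\label{terminal}
If $(B,D,\cP)$ is a rigid triple and $B$ has no $d$-splitting relative to $\cP$ for any $d$, then $O_D(B)=1$.
\end{proposition}

\begin{proof}
Suppose $\chi(\phi(b))\neq\chi(b)$ for some $\phi\in D$ and $b\in B$.

\emph{The limit tree.} Let $U\subset Z$ be non-empty and open, and choose $\rho\in U$ with $\tr\sigma\rho\phi(b)\neq\tr\sigma\rho(b)$. By Lemma~\ref{poly}, $\rho\phi^j\in U$ for all but finitely many $j$, and $\tr\sigma\rho\phi^j(b)$ takes each value finitely often. Thus $\ell(\rho\phi^j(b))\to\infty$. On the other hand, $\ell(\rho\phi^j(g))$ is constant when $g$ lies in a member of $\cP$. So there are a generic ultrafilter $\omega$ and a vertex $v$ such that, along $\omega$, we have $\ell_v(\rho(b))\to\infty$ and $\ell(\rho(g))/\ell_v(\rho(b))\to0$ for all such $g$.

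Let $B$ be generated by a finite set $X$ and $S_1,\dots,S_r\in\cP$. Enlarge $X$ so that it contains $b$ and a subset of each $S_i$ spanning $\spn(S_i)$. Choose $y_\rho\in T_v$ minimizing $\max_{x\in X}d(y_\rho,\rho(x)y_\rho)$, and let $\lambda=\lambda(\rho)\geq\ell_v(\rho(b))$ be the minimum.

Let $S\in\cP$, let $X'\subset S$ be finite with $\spn(X')=\spn(S)$, and let $s\in S$. We claim that for any points $p=p_\rho$ of $T_v$,
\begin{equation}\label{estimate}
d(p,\rho(s)p)\leq4\kappa\max_{x\in X'}d(p,\rho(x)p)+o(\lambda).
\end{equation}
The elements of $X'\cup\{s\}$ and their pairwise products have translation lengths $o(\lambda)$. By Helly's theorem, they all move some point $q$ by $o(\lambda)$. Let $\mu$ be $1$ plus the largest displacement of $p$ or $q$ under $\rho(X')$. If $d(p,q)\leq2\kappa\mu$, the claim is clear. Otherwise apply Lemma~\ref{segment} to $[p,q]$. By Proposition~\ref{rep}(iii), almost always $\rho(s)\in M$, so $\rho(s)$ moves a point at distance $\kappa\mu$ from $p$ by $\ell_v(\rho(s))=o(\lambda)$. This proves the claim.

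By \eqref{estimate}, each element of $B$ moves $y_\rho$ by $O(\lambda)$. So $B$ acts on the ultralimit of the pointed trees $(T_v,y_\rho)$ rescaled by $1/\lambda$. By the choice of $y_\rho$, the set $X$ has no common fixed point there. Hence there is a hyperbolic element, and a minimal subtree $Y$. In the notation above, $X'$ has a common fixed point in $Y$, and by \eqref{estimate} the group $S$ fixes every point that $X'$ fixes. In particular, each member of $\cP$ fixes a point of $Y$.

\emph{Arc stabilizers.} Let $H$ be the stabilizer of an arc $J\subset Y$. Apply Lemma~\ref{segment} to a finite subset of $H$ spanning $\spn(H)$ and to segments converging to $J$. We obtain subgroups $M_\rho$ such that each $h\in H$ almost always has $\rho(h)\in M_\rho$. If $M_\rho$ almost always lies in a proper parabolic subgroup, then $H$ is singular. Its closure in $B$ then belongs to $\cP$ and fixes $J$, so $H$ is closed. Otherwise $M_\rho$ is almost always the cyclic centralizer of a full element. Then $H$ is abelian and its non-trivial elements are regular.

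\emph{Case 1: some arc has a non-trivial singular stabilizer.} Choose such an arc $J$ whose stabilizer $H$ has maximal depth. Every subarc of $J$ then has stabilizer $H$. The group $\Norm_B(H)$ is singular, so it fixes a point $p\in Y$. Shrink $J$ so that the distance to $p$ is injective on $J$. If $gJ\cap J$ contains an arc, then $g$ normalizes $H$, so it preserves the distance to $p$. Hence it fixes that arc and lies in $H$. Therefore, for each segment $I\subset Y$,
\[
\sum_{gH\in B/H}|gJ\cap I|\leq|I|.
\]
It follows that, for Lebesgue-almost every $x\in J$, the set $Bx\cap I$ is finite.

The group $B$ is countable, and every segment of $Y$ lies in one of the countably many segments $I$ joining points of a fixed orbit. So we can choose $x\in J$ which is not an endpoint of any $J\cap I$, and whose orbit meets each segment in a finite set. There are then exactly two directions at $x$, and the stabilizer of $x$ is $H$. Form the simplicial tree with a vertex for each component of $Y\setminus Bx$ and an edge for each point of $Bx$. A subgroup fixing a point of $Y$ fixes a vertex of this tree, while an element whose axis contains $x$ remains hyperbolic. Thus $B$ splits over the closed singular subgroup $H$ relative to $\cP$, contrary to hypothesis.

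\emph{Case 2: every non-trivial element fixing an arc is regular.} If $h\neq1$ fixes an arc $J$, then $\rho(h)$ is almost always hyperbolic, and the fixed set of $h$ lies in the limit of the axes. So tripod stabilizers are trivial. An element fixing a subarc of $J$ commutes with $h$. It therefore translates along the same axes, by $o(\lambda)$, and fixes $J$. Thus Theorem~\ref{guirardel} applies to any finite subfamily of $\cP$ containing $S_1,\dots,S_r$.

Suppose first that $Y$ is a graph of actions as in that theorem. An edge of a simplicial vertex action gives a splitting of $B$ over an arc stabilizer. A Seifert vertex action has trivial kernel, since the kernel fixes a tripod. Its group is then a surface group, which splits along a simple closed curve. The group of an axial vertex action is solvable, hence abelian. It contains hyperbolic elements, which are regular, and it splits as an HNN extension over a subgroup containing the kernel of the action. In the last two cases the point stabilizers of the vertex action are elliptic, so we may refine the graph of actions and collapse the old edges. In all cases $B$ splits over a member of $\cA$, and every subgroup fixing a point of $Y$ is elliptic. This contradicts rigidity.

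So $B$ splits freely relative to each family $\cH$ generated by finitely many members of $\cP$ including the $S_i$. Choose $\cH$ so that the maximal complexity of such a splitting is as small as possible, and let $T$ attain it. Let $\cH'\supset\cH$ be another such family, and let $T'$ have maximal complexity relative to $\cH'$. Then $T'$ also has maximal complexity relative to $\cH$. By Lemma~\ref{maximal}, its vertex groups are elliptic in $T$. Thus $T$ is relative to every $\cH'$, and so to $\cP$. This again contradicts rigidity.
\end{proof}

\begin{theorem}\label{rigid}
If $(B,D,\cP)$ is a rigid triple, then $O_D(B)$ is tame.
\end{theorem}

\begin{proof}
All splittings are relative to $\cP$. If there is no $d$-splitting for any $d$, apply Proposition~\ref{terminal}. Otherwise we use descending induction on the least such $d$, which satisfies $2\leq d\leq N^2$. Let $T$ be a $d$-splitting of maximal complexity. A splitting of a vertex group $B_w$ relative to $\cP_w$ refines $T$, so $(B_w,D_{B_w},\cP_w)$ is a rigid triple. By Lemma~\ref{maximal} and induction, $O_D(B_w)$ is tame.

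We make $T$ invariant by passing to a tree of cylinders, as in \cite{GL11}. If one edge group contains another, they are equal, since both are closed of depth $d$. So the fixed set of an edge group $H$ is a subtree all of whose edges have stabilizer $H$. Replace each such subtree by the cone on its big vertices. This gives a tree $T^*$ with finite quotient. Its vertices correspond to the big vertex groups and the edge groups of $T$, and adjacency is given by inclusion.

By Lemma~\ref{maximal}, any other $d$-splitting $T'$ of maximal complexity has the same elliptic subgroups as $T$. It has the same big vertex groups, as these are the maximal elliptic subgroups of depth greater than $d$. There is an equivariant map from $T$ onto $T'$, so each edge group of $T'$ contains, and hence equals, an edge group of $T$. By symmetry the edge groups are the same. Thus $T^*$ does not depend on $T$, and is $D$-invariant. The stabilizer of the vertex $H$ is $\Norm_B(H)$, which is singular. Theorem~\ref{restrict} now applies to $T^*$.
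\end{proof}

\section{Surfaces and free products}\label{flexible}

For surfaces and free products we show that $\chi$ loses essentially no information. This is where we use that $Z$ is a whole component of $\Hom(G,A)$.

\begin{lemma}\label{bend}
Suppose $g,g'\in G$ and $\chi(g)=\chi(g')$.
\begin{enumerate}
\item If $G=H_1*H_2$, then $g$ and $g'$ have the same translation length in the Bass--Serre tree.
\item Suppose $g,g'\in\pi_1\Sigma\leq G$, where $\Sigma$ is a compact hyperbolic surface. Let $c$ be a two-sided simple closed geodesic in the interior of $\Sigma$ which represents a regular element, and whose Dehn twist extends to an automorphism $\delta$ of $G$. Then $g$ and $g'$ have the same geometric intersection number with $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in A$ be full, and let $x_1,\dots,x_j\notin C(z)$. By Corollary~\ref{axes}, no $x_i$ takes an end of the axis of $z$ to an end of that axis. Hence, for any choice of signs,
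\begin{equation}\label{growth}
\ell_v(x_1z^{\pm m}\cdots x_jz^{\pm m})=jm\,\ell_v(z)+O(1).
\end{equation}

For (i), choose $\rho\in Z$ killing no syllable of the cyclically reduced forms of $g$ and $g'$. There are infinitely many centralizers of full elements, and they meet trivially in pairs. So some full $z$ commutes with none of the images of these syllables. Conjugating the restriction to $H_2$ by $z$ defines a homeomorphism $\beta$ of $\Hom(G,A)$. Some power of $\beta$ preserves $Z$, so $(\beta^m\rho)(g)$ and $(\beta^m\rho)(g')$ have the same trace, and the same $\ell_v$, for infinitely many $m$. By \eqref{growth}, the translation lengths agree.

For (ii), suppose $g$ has intersection number $j>0$ with $c$. Its axis crosses distinct lifts of $c$, so $\delta^m(g)$ is conjugate to $y_1c^{\pm m}\cdots y_jc^{\pm m}$, where no $y_i$ commutes with $c$. Do the same for $g'$. Choose $\rho\in Z$ so that $z=\rho(c)$ is full and commutes with no $\rho(y_i)$, and argue as before with $\beta\rho=\rho\delta$.
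\end{proof}

We use JSJ decompositions in the following form \cite[Corollary 9.1 and Sections 5, 7]{GL17}. An equivalence relation on a family of groups is admissible, in the sense of \cite{GL17}, if it is invariant under conjugation, nested groups are equivalent, and equivalent groups commute.

\begin{theorem}[Guirardel--Levitt]\label{jsj}
Let $B$ be finitely generated, torsion-free and one-ended, and let $\cH$ be any family of subgroups. Let $\cA$ be a family which contains the cyclic subgroups and is closed under overgroups of index two. Suppose the non-trivial members of $\cA$ carry an admissible equivalence relation such that inequivalent groups meet trivially, and the stabilizer of each class is abelian or belongs to $\cH$. Then there is a JSJ tree $T$ over $\cA$ relative to $\cH$, possibly a point. Each vertex group $B_w$ satisfies one of the following.
\begin{enumerate}
\item $B_w$ lies in the stabilizer of a class.
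\item $B_w$ does not split over $\cA$ relative to $\cH_w$ and the incident edge groups.
\item $B_w=\pi_1\Sigma$ for a compact hyperbolic surface $\Sigma$. The incident edge groups and the members of $\cH_w$ are trivial or lie in boundary subgroups, and each boundary subgroup contains a non-trivial one.
\end{enumerate}
The tree of cylinders $T_c$ is invariant under all automorphisms preserving $\cA$, $\cH$ and the relation.
\end{theorem}

Recall that $T_c$ has finite quotient, and that each of its vertex groups is a vertex group of $T$ or the stabilizer of a class. Its edge groups lie in stabilizers of classes. At a vertex coming from $T$, each incident edge group of $T$ lies in an incident edge group of $T_c$.

\begin{proposition}\label{oneended}
If $B$ is a one-ended free factor of $G$, possibly $G$ itself, then $O_E(B)$ is tame.
\end{proposition}

\begin{proof}
Let $\cH$ be the family of singular subgroups of $B$, and restrict our family $\cA$ to $B$. Declare two of its non-trivial members equivalent if they are singular and commensurable, or contain regular elements and commute. By uniqueness of roots and Lemma~\ref{sing}, this relation is admissible and inequivalent groups meet trivially. The stabilizer of a class of the second kind is abelian. If $ga^ig^{-1}=a^j$ with $a\neq1$ and $i\neq0$, then comparing lengths gives $i=\pm j$, so $g$ normalizes $\langle a\rangle$. Hence the stabilizer of a class of the first kind is singular. Overgroups of index two of members of $\cA$ are abelian, and so belong to $\cA$. Thus Theorem~\ref{jsj} applies, and $T_c$ is invariant under $D=E_B$. By Theorem~\ref{restrict}, it is enough to consider the vertex groups of $T_c$.

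\emph{Singular and abelian groups.} If $S$ is singular then $O_D(S)=1$. If $S$ is abelian, it is finitely generated, and it embeds in a quotient of $G$ by a term of the rational lower central series. So $D_S$ acts unipotently on $S$. Hence $O_D(S)$ is finitely generated and nilpotent, and is tame. This also covers all edge groups of $T_c$. Any remaining vertex group $B_w$ fixes a unique vertex of $T_c$, so $D_{B_w}$ permutes the incident edges.

\emph{Vertices of type} (ii). Let $\cP$ consist of the singular subgroups of $B_w$ and the subgroups of the incident edge groups of $T_c$. Let $D'\leq D_{B_w}$ be the subgroup preserving $\chi$ on these groups. Then $(B_w,D',\cP)$ is a rigid triple. As in the proof of Theorem~\ref{restrict}, a finite-index subgroup of $O_D(B_w)$ maps to the product of the groups $O_D(B_e)$, one for each orbit of incident edges. The kernel lies in $O_{D'}(B_w)$, which is tame by Theorem~\ref{rigid}.

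\emph{Vertices of type} (iii). Here $D_{B_w}$ permutes the boundary subgroups, so $O_D(B_w)$ is a quotient of a subgroup of the mapping class group of $\Sigma$. Each interior two-sided simple closed geodesic $c$ represents a regular element. It also defines a splitting of $B$, so its Dehn twist extends to $B$ and then to $G$. By Lemma~\ref{bend}(ii), a mapping class preserving $\chi$ fixes every such $c$. By the Nielsen--Thurston classification, the mapping classes fixing all these curves form a finite group, unless the mapping class group is virtually cyclic. (The exception is the one-holed Klein bottle.) In either case $O_D(B_w)$ is tame.
\end{proof}

For free products we cannot appeal to the outer automorphism groups of the factors, since they need not be tame. We use the following results from \cite[Sections 4, 5]{GL07} and \cite[Section 6]{Hor} instead.

\begin{theorem}[Guirardel--Levitt, Horbez]\label{freeprod}
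Let $H=H_1*\dots*H_p*F_q$ be countable, with $p\geq1$, $p+q\geq2$ and all $H_i\neq1$.
\begin{enumerate}
\item If $H$ is finitely generated and this is its Grushko decomposition, then $\Out(H)$ acts on a contractible complex of finite dimension. Each cell stabilizer has a finite-index subgroup contained in $\prod_i\bigl(H_i^{m_i}\rtimes\Aut(H_i)\bigr)$. The $m_i$ are bounded, and the coordinate in $\Aut(H_i)$ represents the restriction to $H_i$.
\item Suppose each subgroup of each $H_i$, and of its quotient by its centre, is virtually polycyclic or contains $F_2$. Then the same holds for the group of outer automorphisms acting on each $H_i$ as conjugation by an element of $H$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{component}
The group $O_E(G)$ is tame.
\end{proposition}

\begin{proof}
Let $G=G_1*\dots*G_p*F_q$ be the Grushko decomposition. If $G$ is free of rank at most two, then $\IA(G)=\Inn(G)$. If $G=G_1$, apply Proposition~\ref{oneended}. If $G=G_1*G_2$ or $G_1*\Z$, then the amalgam or HNN extension with vertex groups $G_i$ is $\Aut(G)$-invariant, and we apply Theorem~\ref{restrict}. So assume $p+q\geq3$.

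We first show that $O_E(G)=E/\Inn(G)$. Let $\phi\in E$ preserve $\chi$, and write $G=H_1*H_2*H_3$ with non-trivial factors. Consider the splitting whose graph is a tripod with the $H_i$ at its ends. Its length function is the sum of those of three one-edge splittings, so $\phi$ preserves it by Lemma~\ref{bend}(i). Hence $\phi$ is induced by an isometry of the tree \cite{CM}. After composing with an inner automorphism, we may assume that $\phi$ permutes the $H_i$. It preserves each of them, since $H_1(H_i;\Q)\neq0$. For $h\in H_1$, the same argument gives a representative of the outer class of $\phi$ preserving $H_1$, $hH_2h^{-1}$ and $H_3$. It equals $\phi$, because the normalizers of $H_1$ and $H_3$ meet trivially. So $h^{-1}\phi(h)\in H_1\cap H_2=1$. By symmetry, $\phi$ is the identity.

If $p=0$ we are done, as $\Out(F_q)$ is tame. Otherwise, let $Q_i$ be the image of $E_{G_i}$ in $\Aut(G_i)$. It contains $\Inn(G_i)$, and it is torsion-free by Lemma~\ref{poly}. The kernel of $Q_i\to O_E(G_i)$ acts faithfully on $\spn(G_i)$, so it is tame by Lemmas~\ref{linear} and~\ref{orth}. Hence $Q_i$ is tame, by Proposition~\ref{oneended}. The group $E$ preserves the conjugacy class of each $G_i$. In the action of $O_E(G)$ given by Theorem~\ref{freeprod}(i), each cell stabilizer is torsion-free and virtually embeds in $\prod_i(G_i^{m_i}\rtimes Q_i)$. These stabilizers have bounded cohomological dimension, so $O_E(G)$ has finite cohomological dimension.

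For the Tits alternative we enlarge the factors so that the $Q_i$ become inner. Let $V_i$ be $H_1(G_i;\Z)$ modulo torsion. The centre of $G_i$ injects into $V_i$. Indeed, if $z\neq1$ is central, choose $\rho$ with $\rho(z)\neq1$. Then $\rho(G_i)\leq C(\rho(z))$, and this centralizer has a homomorphism to $\Z$ which is non-zero on $\rho(z)$. Therefore $g\mapsto(\ad g,[g])$ embeds $G_i$ in $\widehat G_i=Q_i\times V_i$. Since $Q_i$ acts trivially on $V_i$, conjugation by $\alpha\in Q_i$ induces $\alpha$ on $G_i$. In particular, the centralizer of $G_i$ in $\widehat G_i$ is $V_i$, and this is the centre of $\widehat G_i$.

Put $\widehat G=\widehat G_1*\dots*\widehat G_p*F_q$, which contains $G$. Each $\phi\in E$ acts on $G_i$ as conjugation by an element of $\widehat G$, unique up to $V_i$. So $\phi$ has a unique extension to an endomorphism of $\widehat G$ acting by conjugation on each $\widehat G_i$. By uniqueness, this defines a homomorphism $E\to\Aut(\widehat G)$. The minimal subtree of $G$ in a Bass--Serre tree for this free product has the same quotient graph as the whole tree, and edge stabilizers are trivial. So $G$ is its own normalizer in $\widehat G$, and $E/\Inn(G)$ embeds in $\Out(\widehat G)$. Theorem~\ref{freeprod}(ii) completes the proof.
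\end{proof}

\section{Virtual cohomological dimension and the Tits alternative}

We now drop the standing assumptions on $\G$ and $G$, and carry out the induction.

\begin{theorem}\label{main}
Let $G$ be a finitely generated group and $A$ a right-angled Artin group. The group $\Out_A(G)$ of permutations induced by $\Out(G)$ on $\Hom(G,A)/A$ is virtually torsion-free and has finite virtual cohomological dimension. Each of its subgroups is virtually polycyclic or contains a free group of rank two.
\end{theorem}

\begin{proof}
We may assume $A\neq1$. The set $\Hom(G,A)/A$ contains $\Hom(G,A_\Lambda)/A_\Lambda$ for each $\Lambda$, because $A_\Lambda$ is a retract. Taking $\Lambda$ to be a vertex gives a homomorphism $\Out_A(G)\to GL(\Hom(G,\Z))$. Its kernel is the image $I_\G$ of $\IA(G)$, which is torsion-free by Proposition~\ref{detect} and Lemma~\ref{poly}. So it suffices to prove that $I_\G$ is tame. We use induction on the number of vertices of $\G$.

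If $\G$ is a vertex, then $I_\G=1$. If $\G$ is the join of $\G_1$ and $\G_2$, then $I_\G$ embeds in $I_{\G_1}\times I_{\G_2}$. Suppose $\G$ is irreducible, and consider the homomorphism
\[
I_\G\to\prod_vI_{\G-v}.
\]
Its image is tame by induction. Let $Q\leq\IA(G)$ be the preimage of its kernel.

For each irreducible component $Z$ of $\Hom(G,A)$, let $G_Z=G/\bigcap_{\rho\in Z}\ker\rho$. Then $Z$ is also a component of the closed subset $\Hom(G_Z,A)$, so $(G_Z,Z)$ is as in Section~\ref{singular}. Let $E_Z$ be the associated group. By Lemma~\ref{poly}, $Q$ preserves $Z$, so it maps to $E_Z$. By Proposition~\ref{detect}, the kernel of
\[
Q\to\prod_ZO_{E_Z}(G_Z)
\]
consists exactly of the elements which are trivial in $I_\G$. The image of $Q$ in $I_\G$ therefore embeds in this finite product, which is tame by Proposition~\ref{component}. Hence $I_\G$ is tame.
\end{proof}

\begin{corollary}\label{aut}
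Let $G$ be a finitely generated group with a finite-index subgroup which embeds in a right-angled Artin group $A$, or more generally is residually $A$. Then $\Aut(G)$ is virtually torsion-free and has finite virtual cohomological dimension, and each of its subgroups is virtually polycyclic or contains a free group of rank two.
\end{corollary}

\begin{proof}
Suppose first that $G$ is residually $A$. Let $F$ be the free group on the vertices of $\G$, and extend each $\phi\in\Aut(G)$ to $G*F$ by the identity. Extend each $\rho\colon G\to A$ by the natural surjection $F\to A$. If $\phi$ is trivial in $\Out_A(G*F)$, then $\rho\phi$ is conjugate to $\rho$ by a central element of $A$. So $\rho\phi=\rho$ for all $\rho$, and $\phi=1$. Thus $\Aut(G)$ embeds in $\Out_A(G*F)$.

In general, choose a characteristic finite-index subgroup $G_0$ which is residually $A$. As in the proof of Proposition~\ref{component}, its centre $C$ embeds in $H_1(G_0;\Z)$ modulo torsion. The kernel of $\Aut(G)\to\Aut(G_0)\times\Aut(G/G_0)$ is the group of cocycles $Z^1(G/G_0;C)$, which is free abelian of finite rank.
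\end{proof}

\begin{corollary}\label{out}
Let $G$ be a finitely generated subgroup of $A$. Then $\Out(G)$ has a normal subgroup, consisting of automorphisms induced by conjugation in $A$, with tame quotient. If $G$ is a retract of a finite-index subgroup of $A$, then $\Out(G)$ is tame.
\end{corollary}

\begin{proof}
The kernel of $\Out(G)\to\Out_A(G)$ fixes the conjugacy class of the inclusion, which gives the first statement. Suppose $r\colon A'\to G$ is a retraction, with $A'$ of finite index. If $a\in A'$ normalizes $G$, then $a$ and $r(a)$ induce the same automorphism of $G$. So the kernel is finite. Since $\Out(G)$ is residually finite for virtual retracts \cite{AMS}, it virtually embeds in $\Out_A(G)$.
\end{proof}

Compact special groups are virtual retracts of right-angled Artin groups \cite{HW}. Corollary~\ref{out} thus recovers the statements on vcd and the Tits alternative for $\Out(A)$ in \cite{CV09,Hor} and for compact special groups in \cite{F2}. For compact special groups Fioravanti has also proved that $\Out(G)$ is finitely generated \cite{F3}. Our methods do not address finite generation.

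The normal subgroup in Corollary~\ref{out} cannot be omitted. The Rips construction of \cite{HW} gives a virtually special hyperbolic group mapping onto Thompson's group $V$ with finitely generated kernel. As $V$ is infinite and simple, a finite-index subgroup which embeds in a right-angled Artin group still maps onto $V$. Its kernel $G$ is finitely generated and has trivial centralizer, so $V$ embeds in $\Out(G)$. Hence $\Out(G)$ contains every finite group and a free abelian group of infinite rank, and fails the Tits alternative, although $\Aut(G)$ is tame. We do not know whether $\Out(G)$ is tame for every subgroup $G\leq A$ with a finite classifying space.

\end{document}
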